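\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Hardy's inequality for Dirichlet series}
\author{Claude}
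\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\sum_{n\geq 2}\abs{a_n}/(\sqrt n\log n)\lesssim\Norm{f}{\Hs^1}$ for every Dirichlet series $f=\sum a_nn^{-s}$ in the Hardy space $\Hs^1$. In particular, the multiplicative Hilbert matrix has a bounded symbol. This answers two questions of Brevig, Perfekt, Seip, Siskakis and Vukoti\'c. More generally, we obtain Hardy--Littlewood inequalities with optimal weights for $0<p<2$, and a Fej\'er--Riesz inequality for $0<p<\infty$. Weak factorization fails in $\Hs^1$, and we work with an approximate factorization instead.
\end{abstract}

\maketitle

\section{Introduction}

Coefficient estimates in Hardy spaces go back to Hardy and Littlewood \cite{HL}, who showed that a power series $F(z)=\sum_{n\geq0}a_nz^n$ satisfies
\begin{equation}\label{eq:classical}
\sum_{n\geq 0}\frac{\abs{a_n}^p}{(n+1)^{2-p}}\lesssim\Norm{F}{H^p(\T)}^p,\qquad 0<p\leq 2.
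\end{equation}
The case $p=1$ is Hardy's inequality. Its usual proof writes $F$ as a product of two $H^2$ functions and applies Hilbert's inequality. The same factorization gives Nehari's theorem \cite{Nehari}, by which every bounded Hankel form has a bounded symbol.

The Hardy spaces $\Hs^p$ of Dirichlet series $f(s)=\sum_{n\geq1}a_nn^{-s}$ were introduced by Hedenmalm, Lindqvist and Seip \cite{HLS} and by Bayart \cite{Bayart}. Here the Hankel forms are multiplicative, with matrices $(\rho(mn))$. Helson \cite{Helson} proved that
\begin{equation}\label{eq:helson}
\Big(\sum_{n\geq1}\frac{\abs{a_n}^2}{d(n)}\Big)^{1/2}\leq\Norm{f}{\Hs^1},
\end{equation}
where $d(n)$ is the number of divisors of $n$, and deduced that Hilbert--Schmidt forms have bounded symbols. Ortega-Cerd\`a and Seip \cite{OS} then showed that bounded forms need not have one. Equivalently, $\Hs^1$ is not the weak product of $\Hs^2$ with itself. Later, Brevig, Perfekt, Seip, Siskakis and Vukoti\'c \cite{BPSSV} identified the multiplicative Hilbert matrix
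\begin{equation}\label{eq:matrix}
\Big(\frac{1}{\sqrt{mn}\,\log(mn)}\Big)_{m,n\geq2}
\end{equation}
and showed that its norm is $\pi$. They asked whether it has a bounded symbol, and whether even the analogue of Hardy's inequality,
\begin{equation}\label{eq:hardy}
\abs{a_1}+\sum_{n\geq2}\frac{\abs{a_n}}{\sqrt n\,\log n}\lesssim\Norm{f}{\Hs^1},
\end{equation}
is true. See also the problem list of Saksman and Seip \cite{SS}.

Both are endpoint questions. By \eqref{eq:helson} and the Cauchy--Schwarz inequality, the part $n\leq N$ of the sum in \eqref{eq:hardy} is $\lesssim\sqrt{\log\log N}\,\Norm{f}{\Hs^1}$. The functional $\sum_{n\geq2} a_nn^{-1/2}(\log n)^{-\beta}$ is bounded on $\Hs^p$ for $\beta>1/p$ and unbounded for $\beta<1/p$, see Bayart and Brevig \cite{BB} and Bondarenko, Brevig, Saksman and Seip \cite{BBSS}, where the case $\beta=1/p$, $p\leq1$, is left open. A bounded symbol for \eqref{eq:matrix} would follow from the local embedding of $\Hs^1$ into $L^1$ of the critical line, but Harper \cite{Harper} disproved this embedding. Moreover, without factorization a bounded Hilbert matrix need not come with a Hardy inequality: Bampouras and Perfekt \cite{BP} recently showed that for the Paley--Wiener space of a ball the former is bounded while the latter fails.

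In the theory of commutators, exact factorization is often replaced by the approximate weak factorization argument of Hyt\"onen \cite{Hyt}. One divides by a function that is non-degenerate where it needs to be, accepts an error term, and disposes of the error at the end. Oikari \cite{Oik} showed that the divisor can be built from a subset of its natural support. He used this freedom at the endpoint where the commutator maps into $L^1$. There the test functions of all scales must add up to a bounded function, and he achieved this by placing them on the disjoint major subsets of a sparse collection.

In this article we work on the infinite polytorus, where \eqref{eq:hardy} is an endpoint of the same kind. Known estimates control each scale $\log\log n\approx k$ by the whole of $\Norm{f}{\Hs^1}$, and the difficulty is to add up the scales. We factorize approximately, with a divisor built essentially from the values of $f$ on a small set. Iterating this produces one weight for each scale, and these weights are sparse in the martingale sense. This scheme resembles that of \cite{Hyt,Oik}, but the estimates are necessarily different. The non-degeneracy of the divisor comes from subharmonicity, and its size is controlled by Weissler's hypercontractive inequality \cite{Weissler}, which Bayart \cite{Bayart} first applied to $\Hs^p$.

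The argument gives more than \eqref{eq:hardy}. It reaches all $p<2$, including the critical case $\beta=1/p$ above, and $\log n$ can be replaced by the logarithm of the largest prime factor of $n$. We are not aware of an earlier answer to either question of \cite{BPSSV}. The next theorem summarizes Theorems \ref{thm:HL} and \ref{thm:FR} and Corollary \ref{cor:hankel}.

\begin{thm}\label{thm:main}
Let $0<p<\infty$ and $f(s)=\sum_{n\geq1}a_nn^{-s}\in\Hs^p$.
\begin{enumerate}[(i)]
\item If $p\leq q<2$, then
\[
\abs{a_1}^q+\sum_{n\geq2}\frac{\abs{a_n}^q}{n^{1-q/2}(\log n)^{\gamma}}\lesssim\Norm{f}{\Hs^p}^q,\qquad
\gamma=\Big(1-\frac q2\Big)\Big(\frac2p\Big)^{\frac{q}{2-q}},
\]
and the exponent $\gamma$ cannot be lowered. In particular, taking $p=q=1$, Hardy's inequality \eqref{eq:hardy} holds and the matrix \eqref{eq:matrix} has a bounded symbol.
\item For every $p$ we have
\[
\int_{1/2}^1\sup_{t\in\mathbb R}\abs{f(\sigma+it)}^p\ud\sigma\lesssim\Norm{f}{\Hs^p}^p.
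\]
The supremum can be replaced by $\big(\sum_n\abs{a_n}n^{-\sigma}\big)^p$, for all $f\in\Hs^p$, if and only if $p\leq2$.
\end{enumerate}
\end{thm}

\section{Definitions and preliminaries}

\subsection{Basic notation}
The letter $\ell$ always stands for a prime. We write $\Omega(n)$ for the number of prime factors of $n$, counted with multiplicity, and $P^+(n)$ for the largest of them, with $P^+(1)=1$. For a finite set $J$ of primes, $\gen J$ is the set of positive integers, including $1$, whose prime factors all lie in $J$.

The torus $\T^J$ has the coordinates $z_\ell$, $\ell\in J$, and $\T^\infty$ has one coordinate for each prime. Both carry the Haar probability measure, and $\Norm{\cdot}{p}$ is the corresponding $L^p$ (quasi-)norm. If $n=\prod\ell^{e_\ell}$, we put $z(n)=\prod z_\ell^{e_\ell}$. A \emph{polynomial on $\T^J$} is a finite sum
\[
g(z)=\sum_{n\in\gen J}a_nz(n),
\]
with coefficients in a complex Hilbert space $H$, whose norm is denoted by $\abs{\cdot}$. We write $g_r(z)=g(rz)$, and $g^{[d]}$ for the part of $g$ with $\Omega(n)=d$.

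The notation $A\lesssim B$ means $A\leq CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. The constants $C,c>0$ may change from line to line. They depend only on the exponents $p,q$, and never on $J$ or $H$.

\subsection{Hardy spaces and Hankel forms}
To a Dirichlet polynomial $f(s)=\sum a_nn^{-s}$ we associate its Bohr lift $F(z)=\sum a_nz(n)$, and we set $\Norm{f}{\Hs^p}=\Norm{F}{p}$. The space $\Hs^p$, $0<p<\infty$, is the completion of the Dirichlet polynomials. Its elements are Dirichlet series on $\operatorname{Re}s>1/2$, and the coefficients and point evaluations are continuous functionals, see \cite{Bayart,BBSS}. By Fatou's lemma it is therefore enough to prove our upper bounds for Dirichlet polynomials.

\begin{defn}
The multiplicative Hankel form of a sequence $\rho$ is $\sum_{m,n}\rho(mn)a_ma'_n$, considered on $\Hs^2\times\Hs^2$. A function $b\in L^\infty(\T^\infty)$ is a \emph{bounded symbol} of this form if $\int z(n)b(z)\ud z=\rho(n)$ for all $n\geq1$.
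\end{defn}

By the Hahn--Banach theorem, a bounded symbol exists if and only if $f\mapsto\sum\rho(n)a_n$ is bounded on $\Hs^1$. The norm of this functional is then the least possible $\Norm{b}{\infty}$, and it dominates the norm of the form.

\subsection{Subharmonicity and hypercontractivity}
Let $g$ be a polynomial on $\T^J$. Then $\log\abs g$ is subharmonic in each variable. Suppose that $\Psi:[0,\infty)\to[0,\infty)$ is continuous and non-decreasing, and that $x\mapsto\Psi(e^x)$ is convex. Then $\Psi(\abs g)$ is also subharmonic in each variable, so in the polydisc $\D^J$ it is dominated by the Poisson integral of its boundary values. In particular,
\begin{equation}\label{eq:subharm}
\Psi(\abs{g_r})\leq P_r\big[\Psi(\abs g)\big]\qquad\text{on }\T^J,
\end{equation}
where $P_r$ is the convolution with the Poisson kernel of radius $r$ in each variable.

The following theorem is due to Weissler \cite{Weissler} in one variable. It extends to $\T^J$ by Minkowski's integral inequality.

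\begin{thm}\label{thm:weissler}
Let $1<u\leq v<\infty$ and $0\leq r\leq\sqrt{(u-1)/(v-1)}$. Then $\Norm{P_rh}{v}\leq\Norm{h}{u}$ for all $h\in L^u(\T^J)$.
\end{thm}

Let $0<\alpha<p\leq v$. Apply \eqref{eq:subharm} with $\Psi(t)=t^\alpha$, then Theorem \ref{thm:weissler} with the exponents $p/\alpha$ and $v/\alpha$, and let $\alpha\to0$. This gives the well-known analytic version, here for Hilbert space valued polynomials:
\begin{equation}\label{eq:analytic}
\Norm{g_r}{v}\leq\Norm{g}{p},\qquad 0<p\leq v<\infty,\quad 0\leq r\leq\sqrt{p/v}.
\end{equation}

\subsection{Scales and sparse weights}
Let $y_k=\exp(e^k)$ for $k=0,1,2,\dots$. By Mertens' theorem,
\begin{equation}\label{eq:mertens}
\sum_{y_j<\ell\leq y_k}\frac1\ell=k-j+O(1),\qquad 0\leq j\leq k.
\end{equation}
Let $\E_k$ be the conditional expectation that integrates out the variables $z_\ell$ with $\ell>y_k$. For the Bohr lift $F$ of a Dirichlet polynomial we write
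\[
F_k=\E_kF=\sum_{P^+(n)\leq y_k}a_nz(n).
\]
Martingales of this kind were used in the study of $\Hs^p$ by Aleman, Olsen and Saksman \cite{AOS}. We need the following standard Carleson embedding. Its hypothesis is the form that sparseness takes in this paper.

\begin{lem}\label{lem:carleson}
Let $0<p<\infty$ and $k_0\geq0$. Let $W_k\geq0$ be functions on $\T^\infty$ such that $\sum_{k\geq j}\E_jW_k\leq C_0$ for all $j\geq k_0$. Then
\[
\sum_{k\geq k_0}\int W_k\abs{F_k}^p\leq4C_0\Norm{F}{p}^p.
\]
\end{lem}

\begin{proof}
By subharmonicity, $\abs{F_k}^{p/2}\leq\E_k\abs F^{p/2}$. Hence Doob's $L^2$ inequality gives $\int\sup_k\abs{F_k}^p\leq4\Norm Fp^p$. Put $M_k=\max_{k_0\leq j\leq k}\abs{F_j}^p$ and $M_{k_0-1}=0$. The increment $M_j-M_{j-1}$ is non-negative and depends only on the variables with $\ell\leq y_j$. Therefore
\[
\sum_{k\geq k_0}\int W_kM_k=\sum_{j\geq k_0}\int(M_j-M_{j-1})\sum_{k\geq j}\E_jW_k\leq C_0\int\sup_k\abs{F_k}^p.\qedhere
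\]
\end{proof}

\section{Approximate factorization on the polytorus}

In this section we fix $0<p<2$ and a large parameter $m\geq m_0$, where $m_0$ depends only on $p$. We set
\begin{equation}\label{eq:parameters}
\alpha=m^{-3/2},\qquad r=\sqrt{\frac{p-\alpha}{2-\alpha}},\qquad\kappa=\sqrt{\frac{\max(p,1)}{2}}<1,\qquad A=\kappa^{-m/4}.
\end{equation}
We require that $\alpha\leq p/2$ and $m^{2/p}\leq A^{1/2}$ for all $m\geq m_0$. Note that $p/4\leq r^2\leq p/2$. To a polynomial $g$ on $\T^J$ we attach the set
\begin{equation}\label{eq:E}
E(g)=\big\{z\in\T^J:\abs{g(z)}^p>m^2\Norm gp^p\big\},\qquad\abs{E(g)}\leq m^{-2}.
\end{equation}

The goal is Proposition \ref{prop:local}. It says that, for the terms of high degree, the inequality \eqref{eq:analytic} essentially needs only the values of $g$ on $E(g)$. Cutting $g$ off to $E(g)$ would destroy subharmonicity, so we use a softer truncation.

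\begin{lem}\label{lem:theta}
Define $\Theta(0)=0$ and
\[
\Theta(t)=\begin{cases}A\big(1-\alpha\log(A/t)\big)_+^{1/\alpha},&0<t<A,\\ t,&t\geq A.\end{cases}
\]
Then $\Psi=\Theta^\alpha$ is admissible in \eqref{eq:subharm}. Moreover, $\Theta(t)\leq t$ for all $t\geq 0$, and
\begin{equation}\label{eq:theta}
\Theta(t)\leq e^{-c\sqrt m}\,t,\qquad 0\leq t\leq A^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
For $x\geq\log A$ the function $\Psi(e^x)$ equals $e^{\alpha x}$. For $x\leq\log A$ it is the positive part of the tangent line of $e^{\alpha x}$ at $\log A$. Hence it is convex and non-decreasing, and it vanishes near $-\infty$.

Let $0<t<A$ and $y=\alpha\log(A/t)$. Since $(1-y)_+\leq e^{-y-y^2/2}$, we have
\[
\Theta(t)\leq t\exp\Big(-\frac\alpha2\log^2\frac At\Big)\leq t.
\]
If $t\leq A^{1/2}$, then $\log(A/t)\geq\frac m8\log\frac1\kappa$. As $\alpha m^2=\sqrt m$, this gives \eqref{eq:theta}.
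\end{proof}

\begin{prop}\label{prop:factor}
Let $g$ be a polynomial on $\T^J$ with $\Norm gp=1$. Then we can write
\begin{equation}\label{eq:factor}
g_r=G\psi+\wt g,\qquad\abs\psi\leq1,\qquad\abs{\wt g}\leq A,
\end{equation}
where $G\geq0$ is a scalar function that satisfies
\begin{equation}\label{eq:G}
\Norm G2\leq1,\qquad\Norm G2^p\leq\int_{E(g)}\abs g^p+e^{-c\sqrt m}.
\end{equation}
\end{prop}

\begin{proof}
We take
\[
G=\big(P_r\big[\Theta(\abs g)^\alpha\big]\big)^{1/\alpha},\qquad U=\{z\in\T^J:\abs{g_r(z)}>A\}.
\]
By Lemma \ref{lem:theta} and \eqref{eq:subharm} we have $G\geq\Theta(\abs{g_r})$. So $G\geq\abs{g_r}>A$ on $U$, and there we may divide by $G$. Let $\psi=g_r/G$ on $U$ and $\psi=0$ elsewhere, and let $\wt g=1_{U^c}g_r$. Then \eqref{eq:factor} holds.

The radius $r$ was chosen so that $r^2=(u-1)/(v-1)$ for $u=p/\alpha$ and $v=2/\alpha$. Thus Theorem \ref{thm:weissler} gives
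\[
\Norm G2=\big\|P_r[\Theta(\abs g)^\alpha]\big\|_{2/\alpha}^{1/\alpha}\leq\big\|\Theta(\abs g)^\alpha\big\|_{p/\alpha}^{1/\alpha}=\Norm{\Theta(\abs g)}{p}.
\]
We have $\Theta(\abs g)\leq\abs g$ everywhere. Outside $E(g)$ we have $\abs g\leq m^{2/p}\leq A^{1/2}$, so \eqref{eq:theta} applies there. Both claims in \eqref{eq:G} follow.
\end{proof}

The error $\wt g$ is not small pointwise, but it is negligible when tested against the terms of high degree. The terms of low degree we simply damp.

\begin{defn}\label{defn:omega}
With $r$ as in \eqref{eq:parameters}, let
\[
\omega_m(n)=\begin{cases}r^{2\Omega(n)},&\Omega(n)\geq m/2,\\ e^{-2\sqrt m}\,r^{2\Omega(n)},&\Omega(n)<m/2.\end{cases}
\]
\end{defn}

\begin{prop}\label{prop:local}
If $m_0$ is large enough, then for all $m\geq m_0$ and every polynomial $g=\sum a_nz(n)$ on $\T^J$ we have
\begin{equation}\label{eq:local}
\Big(\sum_{n\in\gen J}\omega_m(n)\abs{a_n}^2\Big)^{p/2}\leq\int_{\T^J}\big(m^{-2}+1_{E(g)}\big)\abs g^p.
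\end{equation}
\end{prop}

\begin{proof}
We may assume that $\Norm gp=1$. Put
\[
\varphi=\sum_{d\geq m/2}r^dg^{[d]},\qquad X=\Norm\varphi2.
\]
We first show that $\varphi$ is small in $L^1$. Let $R=\min(1,\sqrt p)$. Then $\Norm{g_R}1\leq1$, by H\"older's inequality if $p\geq1$ and by \eqref{eq:analytic} if $p<1$. Since
\[
R^dg^{[d]}(z)=\int_\T g_R(\lambda z)\lambda^{-d}\ud\lambda,
\]
we get $\Norm{g^{[d]}}1\leq R^{-d}$. As $r/R\leq\kappa$, it follows that
\begin{equation}\label{eq:L1small}
\Norm\varphi1\leq\frac{\kappa^{m/2}}{1-\kappa}.
\end{equation}

Next we test the factorization \eqref{eq:factor} against $\varphi$. By orthogonality and \eqref{eq:L1small},
\[
X^2=\int(g_r,\varphi)_H\leq\int G\abs\varphi+A\Norm\varphi1\leq X\Norm G2+\frac{\kappa^{m/4}}{1-\kappa}.
\]
The quantity $X$ is finite and appears on both sides. Solving for it, we find
\[
X\leq\Norm G2+C\kappa^{m/8}.
\]
For the terms of low degree we use $\Norm{g_r}2\leq1$, which is a case of \eqref{eq:analytic}. Altogether,
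\[
\Big(\sum_n\omega_m(n)\abs{a_n}^2\Big)^{1/2}\leq X+e^{-\sqrt m}\Norm{g_r}2\leq\Norm G2+Ce^{-\sqrt m}.
\]
For $Y,\delta\in[0,1]$ we have $(Y+\delta)^p\leq Y^p+C\delta^{\min(p,1)}$. Hence, by \eqref{eq:G}, the left-hand side of \eqref{eq:local} is at most
\[
\int_{E(g)}\abs g^p+Ce^{-c\sqrt m}.
\]
The last term is at most $m^{-2}$ when $m_0$ is large.
\end{proof}

\begin{rem}
It matters that there is no constant in front of $1_{E(g)}$ in \eqref{eq:local}, because we will iterate this estimate an unbounded number of times.
\end{rem}

\section{Summation over the scales}

Throughout this section $0<p,q<2$, and
\begin{equation}\label{eq:exponents}
\theta=\frac q{2-q},\qquad\tau=\Big(\frac2p\Big)^\theta>1,\qquad\gamma=\Big(1-\frac q2\Big)\tau.
\end{equation}
We fix $m_0$ as in Proposition \ref{prop:local}, and an integer $k_0\geq 0$ with $y_{k_0}\geq2(4/p)^\theta$. For $f=\sum a_nn^{-s}$ we write
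\begin{equation}\label{eq:S}
S_k=\Big(\sum_{P^+(n)\leq y_k}\frac{\abs{a_n}^q}{n^{1-q/2}}\Big)^{1/q}.
\end{equation}

The first lemma shows that replacing the weight $(p/2)^{\Omega(n)}$ of \eqref{eq:analytic} by $\omega_m(n)$ costs almost nothing on the dual side.

\begin{lem}\label{lem:dual}
Let $J$ be a finite set of primes larger than $y_{k_0}$. Then
\begin{equation}\label{eq:dual1}
\sum_{n\in\gen J}\frac{\tau^{\Omega(n)}}{n}\leq\exp\Big(\sum_{\ell\in J}\Big(\frac\tau\ell+\frac C{\ell^2}\Big)\Big).
\end{equation}
If $J=\{\ell:y_j<\ell\leq y_{j+m}\}$ for integers $j\geq k_0$ and $m\geq m_0$, then also
\begin{equation}\label{eq:dual2}
\sum_{n\in\gen J}\frac1{n\,\omega_m(n)^\theta}\leq\exp\Big(\frac C{\sqrt m}+\sum_{\ell\in J}\Big(\frac\tau\ell+\frac C{\ell^2}\Big)\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $0<t\leq(4/p)^\theta$. Then $t/\ell\leq1/2$ for $\ell\in J$, and so
\begin{equation}\label{eq:euler}
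Z(t):=\sum_{n\in\gen J}\frac{t^{\Omega(n)}}n=\prod_{\ell\in J}\Big(1-\frac t\ell\Big)^{-1}\leq\exp\Big(\sum_{\ell\in J}\Big(\frac t\ell+\frac{t^2}{\ell^2}\Big)\Big).
\end{equation}
The choice $t=\tau$ gives \eqref{eq:dual1}.

For \eqref{eq:dual2} we take $t=r^{-2\theta}$, so that $1<t\leq(4/p)^\theta$ and $t=\tau+O(m^{-3/2})$. The indicator of $\Omega(n)<m/2$ is at most $2^{m/2-\Omega(n)}$. Hence the sum in \eqref{eq:dual2} is at most
\[
Z(t)+e^{2\theta\sqrt m}\,2^{m/2}Z(t/2).
\]
For $0\leq x\leq1$ we have $1-x\leq(1-x/2)e^{-x/2}$. Together with \eqref{eq:mertens} and $t>1$, this gives $Z(t/2)\lesssim e^{-m/2}Z(t)$. So the sum is at most
\[
\big(1+Ce^{2\theta\sqrt m}(2/e)^{m/2}\big)Z(t)\leq\big(1+Cm^{-1/2}\big)Z(t).
\]
It remains to use \eqref{eq:euler} and to note that $(t-\tau)\sum_{\ell\in J}1/\ell=O(m^{-1/2})$.
\end{proof}

We now iterate Proposition \ref{prop:local}. As in the proof of \eqref{eq:helson} in \cite{Helson}, the variables are treated successively. Here we treat them in blocks whose lengths grow geometrically with the distance from the scale $k$.

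\begin{prop}\label{prop:scale}
Let $f$ be a Dirichlet polynomial and $k\geq k_0$. Then there is a function $W_k\geq0$ on $\T^\infty$ such that
\begin{equation}\label{eq:scale}
\big(e^{-\gamma k/q}S_k\big)^p\lesssim\int W_k\abs{F_k}^p
\end{equation}
and
\begin{equation}\label{eq:sparse}
\E_jW_k\lesssim(1+k-j)^{-2},\qquad k_0\leq j\leq k.
\end{equation}
\end{prop}

\begin{proof}
\emph{The blocks.} Let $I$ be the set, possibly empty, of the integers $i$ with $2^i\geq m_0$ and $k-2^{i+1}\geq k_0$. For $i\in I$ put
\[
J_i=\{\ell:y_{k-2^{i+1}}<\ell\leq y_{k-2^i}\}.
\]
The primes in $(y_{k_0},y_k]$ that belong to no $J_i$ form at most two intervals of primes, which we call plain blocks. Let $B_0=\{\ell\leq y_{k_0}\}$, and let $B_1,\dots,B_M$ be the sets $J_i$ and the plain blocks, in increasing order. Then $B_0,\dots,B_M$ partition the primes up to $y_k$.

To each block we attach a weight $v_\nu>0$ on $\gen{B_\nu}$, and to each Hilbert space valued polynomial $g=\sum c_nz(n)$ on $\T^{B_\nu}$ a function $w_\nu[g]$, in such a way that
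\begin{equation}\label{eq:block}
\Big(\sum_{n\in\gen{B_\nu}}v_\nu(n)\abs{c_n}^2\Big)^{p/2}\leq\int_{\T^{B_\nu}}w_\nu[g]\,\abs g^p.
\end{equation}
There are three cases.
\begin{enumerate}[(a)]
\item If $B_\nu=J_i$, let $m=2^i$, $v_\nu=\omega_m$ and $w_\nu[g]=m^{-2}+1_{E(g)}$. Then \eqref{eq:block} is Proposition \ref{prop:local}.
\item If $B_\nu$ is plain, let $v_\nu(n)=(p/2)^{\Omega(n)}$ and $w_\nu[g]=1$. Then \eqref{eq:block} is \eqref{eq:analytic} with the exponents $p$ and $2$.
\item For $B_0$, let $v_0(n)=n^{-1/(2\theta)}$ and let $w_0[g]$ be a large constant. The sum in \eqref{eq:block} is the mean of $\abs g^2$ over the torus with the radii $\ell^{-1/(4\theta)}$, $\ell\in B_0$. This is a fixed compact subset of $\D^{B_0}$, and on it $\abs g^p\lesssim\Norm gp^p$ by the Poisson integral bound.
\end{enumerate}

\emph{The iteration.} Every $n$ with $P^+(n)\leq y_k$ factors uniquely as $n=n_0\cdots n_M$ with $n_\nu\in\gen{B_\nu}$. Put $v(n)=\prod_\nu v_\nu(n_\nu)$. Let $z^\nu$ denote the variables of the block $B_\nu$. For $-1\leq\nu\leq M$, let $H_\nu$ be the Hilbert space of power series in $z^{\nu+1},\dots,z^M$ whose coefficients are square summable with the weight $v_{\nu+1}\cdots v_M$. In particular $H_M=\C$. Define
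\[
\xi_\nu(z^0,\dots,z^\nu)=\Norm{F_k(z^0,\dots,z^\nu,\,\cdot\,)}{H_\nu},
\]
so that
\[
\xi_{-1}^2=\sum_{P^+(n)\leq y_k}v(n)\abs{a_n}^2,\qquad\xi_M=\abs{F_k}.
\]
Fix $z^0,\dots,z^{\nu-1}$, and apply \eqref{eq:block} to the $H_\nu$-valued polynomial $g(z^\nu)=F_k(z^0,\dots,z^\nu,\,\cdot\,)$. Its left-hand side is $\xi_{\nu-1}^p$, and $\abs g=\xi_\nu$. Thus
\[
\xi_{\nu-1}^p\leq\int w_\nu\,\xi_\nu^p\ud z^\nu,
\]
where $w_\nu=w_\nu[g]$ is now a function of $z^0,\dots,z^\nu$. It is measurable, since in the case (a) the set $E(g)$ is given by the condition $\xi_\nu^p>m^2\int\xi_\nu^p\ud z^\nu$. Chaining these estimates for $\nu=0,\dots,M$, we get
\begin{equation}\label{eq:chain}
\xi_{-1}^p\leq\int W_k\abs{F_k}^p,\qquad W_k:=\prod_{\nu=0}^Mw_\nu.
\end{equation}

\emph{Proof of \eqref{eq:scale}.} Since $\theta(1-q/2)=q/2$, H\"older's inequality gives
\[
S_k^q\leq\xi_{-1}^q\,D^{1-q/2},\qquad D=\sum_{P^+(n)\leq y_k}\frac1{n\,v(n)^\theta}=\prod_{\nu=0}^M\sum_{n\in\gen{B_\nu}}\frac1{n\,v_\nu(n)^\theta}.
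\]
The factor of $B_0$ is the constant $\prod_{\ell\in B_0}(1-\ell^{-1/2})^{-1}$. The other factors are estimated in Lemma \ref{lem:dual}. As $\sum_{i\geq0}2^{-i/2}$ and $\sum_\ell\ell^{-2}$ converge, \eqref{eq:mertens} gives $D\lesssim e^{\tau k}$. Hence $S_k\lesssim e^{\gamma k/q}\xi_{-1}$, and \eqref{eq:scale} follows from \eqref{eq:chain}.

\emph{Proof of \eqref{eq:sparse}.} In the case (a) we have $w_\nu\leq1+4^{-i}$. So the product of any subfamily of the functions $w_\nu$ is $\lesssim1$. This already proves \eqref{eq:sparse} when $k-j<4m_0$.

Otherwise choose $i$ with $2^{i+1}\leq k-j<2^{i+2}$. Then $2^i>m_0$ and $k-2^{i+1}\geq j\geq k_0$. Thus $i\in I$, and all primes of $J_i$ are larger than $y_j$. Let $B_\nu=J_i$. By \eqref{eq:E}, for all values of the remaining variables,
\[
\int W_k\ud z^\nu\lesssim\int w_\nu\ud z^\nu\leq2\cdot4^{-i}\lesssim(k-j)^{-2}.
\]
The variables $z^\nu$ are among those that $\E_j$ integrates out, and \eqref{eq:sparse} follows.
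\end{proof}

\begin{thm}\label{thm:scales}
Let $0<p,q<2$ and $f\in\Hs^p$. With the notation \eqref{eq:exponents} and \eqref{eq:S}, we have
\[
\sum_{k\geq0}\big(e^{-\gamma k/q}S_k\big)^p\lesssim\Norm f{\Hs^p}^p.
\]
\end{thm}

\begin{proof}
Let $f$ be a Dirichlet polynomial. By \eqref{eq:sparse}, the weights of Proposition \ref{prop:scale} satisfy the hypothesis of Lemma \ref{lem:carleson} with $C_0\lesssim1$. Together with \eqref{eq:scale}, this bounds the sum over $k\geq k_0$. For $k<k_0$ we use $S_k\leq S_{k_0}$.
\end{proof}

\section{The case $p\leq q$}

In this range Theorem \ref{thm:scales} turns into a weighted $\ell^q$ estimate for the coefficients. Since $P^+(n)\leq n$, the next theorem contains the inequality in Theorem \ref{thm:main}(i).

\begin{thm}\label{thm:HL}
Let $0<p\leq q<2$, and let $\gamma$ be as in \eqref{eq:exponents}. Then, for all $f\in\Hs^p$,
\begin{equation}\label{eq:HL}
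\abs{a_1}^q+\sum_{n\geq2}\frac{\abs{a_n}^q}{n^{1-q/2}\big(\log P^+(n)\big)^\gamma}\lesssim\Norm f{\Hs^p}^q.
\end{equation}
On the other hand, if $0\leq\eta(n)\to\infty$, then there is no constant $C$ such that
\begin{equation}\label{eq:false}
\sum_{n\geq2}\frac{\eta(n)\abs{a_n}^q}{n^{1-q/2}(\log n)^\gamma}\leq C\Norm f{\Hs^p}^q
\end{equation}
for all Dirichlet polynomials $f$.
\end{thm}

\begin{proof}
If $n\geq2$ and $k\geq0$ is the least integer with $P^+(n)\leq y_k$, then $\log P^+(n)\sim e^k$. Since $p\leq q$, the left-hand side of \eqref{eq:HL} is therefore
\[
\lesssim\sum_{k\geq0}e^{-\gamma k}S_k^q\leq\Big(\sum_{k\geq0}\big(e^{-\gamma k/q}S_k\big)^p\Big)^{q/p},
\]
and Theorem \ref{thm:scales} applies.

For the second claim let $\beta=(2/p)^{1/(2-q)}$, so that $\beta^q=p\beta^2/2=\tau$. For large $y$ consider
\[
F(z)=\prod_{\ell\leq y}\big(1+\beta\ell^{-1/2}z_\ell\big).
\]
We have $\int_\T\abs{1+x\lambda}^p\ud\lambda=1+p^2x^2/4+O(x^4)$ as $x\to0$. So Mertens' theorem gives
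\[
\Norm Fp^q\sim(\log y)^{pq\beta^2/4}=(\log y)^{\tau-\gamma}.
\]
The numbers $c_n=\abs{a_n}^qn^{q/2-1}$ equal $\tau^{\Omega(n)}/n$ for square-free $n$ with $P^+(n)\leq y$, and vanish otherwise. They satisfy
\[
Z:=\sum_nc_n=\prod_{\ell\leq y}\Big(1+\frac\tau\ell\Big)\sim(\log y)^\tau,\qquad
\sum_nc_n\log n\leq Z\sum_{\ell\leq y}\frac{\tau\log\ell}\ell\lesssim Z\log y.
\]
Thus the integers with $\log n\leq C\log y$ carry at least half of the mass $Z$. For a fixed $N$, the integers $n\leq N$ carry a mass that stays bounded as $y\to\infty$. Hence, for large $y$, the left-hand side of \eqref{eq:false} is
\[
\gtrsim(\log y)^{\tau-\gamma}\inf_{n>N}\eta(n).
\]
Letting $N\to\infty$ rules out \eqref{eq:false}.
\end{proof}

\begin{rem}
For $q=1$ we have $\gamma=1/p$, and so
\[
\sum_{n\geq2}\frac{\abs{a_n}}{\sqrt n\,(\log n)^{1/p}}\lesssim\Norm f{\Hs^p},\qquad0<p\leq1.
\]
The case $p=q$ of \eqref{eq:HL} is the counterpart of \eqref{eq:classical}. There $\gamma=(1-p/2)(1+1/\theta)^\theta$, which is larger than $2-p$ when $1<p<2$. In this range the inequality suggested by formal interpolation between \eqref{eq:hardy} and Parseval's identity is therefore false.
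\end{rem}

\section{The case $q=1$}

We turn to estimates on the real axis. For $f=\sum a_nn^{-s}$, and for a positive Borel measure $\mu$ on $(1/2,\infty)$, we write
\[
f^\#(\sigma)=\sum_{n\geq1}\abs{a_n}n^{-\sigma},\qquad[\mu]=\sup_{\delta>0}\frac{\mu\big((\frac12,\frac12+\delta]\big)}{\min(\delta,1)}.
\]
Taking $\mu$ to be the Lebesgue measure on $(1/2,1)$ in the next theorem gives Theorem \ref{thm:main}(ii).

\begin{thm}\label{thm:FR}
Let $0<p<\infty$. Then
\begin{equation}\label{eq:FR}
\int\sup_{t\in\mathbb R}\abs{f(\sigma+it)}^p\ud\mu(\sigma)\lesssim[\mu]\Norm f{\Hs^p}^p.
\end{equation}
If $p\leq2$, then even
\begin{equation}\label{eq:majorant}
\int f^\#(\sigma)^p\ud\mu(\sigma)\lesssim[\mu]\Norm f{\Hs^p}^p,
\end{equation}
while for $p>2$ this fails for the Lebesgue measure on $(1/2,1)$. Conversely, if $\int\abs{f(\sigma)}^p\ud\mu\leq K\Norm f{\Hs^p}^p$ for all Dirichlet polynomials with non-negative coefficients, then $[\mu]\lesssim K$.
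\end{thm}

\begin{proof}
Let $f$ be a Dirichlet polynomial, and suppose first that $p\leq2$. Let $S_k$ be as in \eqref{eq:S} with $q=1$, and put $x_k=e^{-k/p}S_k$. We claim that
\begin{equation}\label{eq:xk}
\sum_{k\geq0}x_k^p\lesssim\Norm f{\Hs^p}^p.
\end{equation}
For $p<2$ this is Theorem \ref{thm:scales}. For $p=2$, the Cauchy--Schwarz inequality and $\sum_{P^+(n)\leq y_j}1/n\lesssim e^j$ give
\[
x_k\lesssim\sum_{j=0}^ke^{(j-k)/2}\Norm{F_j-F_{j-1}}2,\qquad F_{-1}=0,
\]
and \eqref{eq:xk} follows from Young's inequality and orthogonality.

Split $(1/2,\infty)$ into the intervals $\Delta_0=\{\sigma-\frac12>e^{-1}\}$ and $\Delta_k=\{e^{-k-1}<\sigma-\frac12\leq e^{-k}\}$, $k\geq1$. Then $\mu(\Delta_k)\leq e^{-k}[\mu]$ for all $k\geq 0$. If $\sigma\in\Delta_k$ and $P^+(n)>y_{k+j-1}$ with $j\geq1$, then $n^{1/2-\sigma}\leq\exp(-e^{j-2})$. Hence
\[
e^{-k/p}f^\#(\sigma)\leq x_k+\sum_{j\geq1}e^{j/p}\exp(-e^{j-2})\,x_{k+j},\qquad\sigma\in\Delta_k.
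\]
The coefficients on the right decay faster than exponentially. So \eqref{eq:majorant} follows from \eqref{eq:xk} and the triangle inequality in $\ell^p$, or the $p$-triangle inequality if $p<1$.

Since $\abs{f(\sigma+it)}\leq f^\#(\sigma)$, we have also proved \eqref{eq:FR} for $p\leq2$. For $p>2$, choose an integer $N$ with $p/N\leq2$ and apply \eqref{eq:FR} to $f^N$ with the exponent $p/N$.

Next let $p>2$ and $f=\sum_{n\leq y}\varepsilon_nn^{-1/2-s}$. By Khintchine's inequality there are signs $\varepsilon_n$ for which $\Norm f{\Hs^p}^p\lesssim(\log y)^{p/2}$. On the other hand, $f^\#(\sigma)\gtrsim\log y$ for $\sigma\leq1/2+1/\log y$, and so $\int_{1/2}^1f^\#(\sigma)^p\ud\sigma\gtrsim(\log y)^{p-1}$. As $p-1>p/2$, the estimate \eqref{eq:majorant} fails.

For the converse, let $\delta>0$ and
\[
F(z)=\prod_{\ell\leq y}\big(1-\ell^{-1/2-\delta}z_\ell\big)^{-2/p},\qquad Z=\prod_{\ell\leq y}\big(1-\ell^{-1-2\delta}\big)^{-1}.
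\]
On the closed polydisc, $F$ is a uniform limit of polynomials with non-negative coefficients, so we may test with it. We have $\Norm Fp^p=Z$, and $f(\sigma)^p\geq Z^2$ for $\sigma\leq1/2+\delta$. Thus $\mu((\frac12,\frac12+\delta])\leq K/Z$. As $y\to\infty$, the product $Z$ tends to $\zeta(1+2\delta)\gtrsim1/\min(\delta,1)$.
\end{proof}

We can now read off the consequences for Hankel forms. Part (ii) below is a Nehari theorem for moment sequences. Its additive model is a theorem of Widom \cite{Widom}, and multiplicative moment matrices were studied by Perfekt and Pushnitski \cite{PP}.

\begin{cor}\label{cor:hankel}
\leavevmode
\begin{enumerate}[(i)]
\item Suppose that $\abs{\rho(1)}\leq1$ and $\abs{\rho(n)}\leq1/(\sqrt n\log P^+(n))$ for $n\geq2$. Then the Hankel form of $\rho$ has a symbol $b$ with $\Norm b\infty\lesssim1$. In particular, the multiplicative Hilbert matrix has a bounded symbol.
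\item Let $\rho(n)=\int n^{-\sigma}\ud\mu(\sigma)$ for a finite positive measure $\mu$ on $(1/2,\infty)$. Then the Hankel form of $\rho$ is bounded if and only if it has a bounded symbol. Its norm and the least norm of a symbol are both comparable to $[\mu]$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), the functional $\sum\rho(n)a_n$ has norm $\lesssim1$ on $\Hs^1$ by \eqref{eq:HL} with $p=q=1$.

In (ii), the functional is $f\mapsto\int f\ud\mu$, and its norm on $\Hs^1$ is $\lesssim[\mu]$ by \eqref{eq:FR}. The form is $(f,f')\mapsto\int ff'\ud\mu$. Taking $f=f'$ with non-negative coefficients, we see from the last claim of Theorem \ref{thm:FR}, with $p=2$, that its norm is $\gtrsim[\mu]$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Extension to the vector-valued setting}

The results of Section 3 were proved for polynomials with values in a Hilbert space. In Proposition \ref{prop:scale} we can therefore start from an arbitrary Hilbert space $H_M=H$ in place of $\C$. Lemma \ref{lem:carleson} uses only the subharmonicity of $\abs F^{p/2}$, and the deduction of \eqref{eq:HL} involves only the numbers $\abs{a_n}$. So the same proof gives the following.

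\begin{thm}
Let $0<p\leq q<2$. The inequality \eqref{eq:HL} holds for Dirichlet polynomials with coefficients in any Hilbert space $H$, with a constant that does not depend on $H$.
\end{thm}

Our method gives no useful value for the best constant $C$ in
\[
\sum_{n\geq2}\frac{\abs{a_n}}{\sqrt n\,\log n}\leq C\Norm f{\Hs^1}.
\]
It is at least $\pi$, the norm of \eqref{eq:matrix}. We do not know whether $C=\pi$, as it is on the disc.

\end{document}
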